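# Finite-time blow-up of smooth solutions of the degenerate lake equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inviscid lake equations can form a singularity in finite time from $C^\infty$ data, without forcing. This happens in every smooth, simply connected, mirror-symmetric lake whose depth vanishes like $\operatorname{dist}(\cdot,\partial\Omega)^\alpha$ with $0<\alpha\le\alpha_0$, where $\alpha_0$ is an absolute constant. The proof compares interior trajectories with trajectories on the shore, and then applies a maximum principle to the time-integrated shore vorticity.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded, simply connected $C^\infty$ domain. Let $\varphi\in C^\infty(\overline\Omega)$ be positive in $\Omega$, with $\varphi=0$ and $\nabla\varphi\ne0$ on $\partial\Omega$. The lake equations with depth $b=\varphi^\alpha$ are
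$$
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}(bu)=0,\qquad u\cdot n|_{\partial\Omega}=0. \tag{1}
$$
The vorticity $\omega=\operatorname{curl}u$ solves $\partial_t\omega+\operatorname{div}(u\omega)=0$, so $\omega/b$ is transported. For $\alpha=0$ these are the two-dimensional Euler equations, whose smooth solutions are global. We ask whether smooth solutions remain global when the depth vanishes at the shore.

**Previous results.** Levermore, Oliver and Titi [15] proved global well-posedness when $b$ is bounded below. For $b=\varphi^\alpha$, Bresch and Métivier [3] proved global existence and uniqueness of weak solutions when $\omega_0/b\in L^\infty$. Rough lakes and degenerating islands are treated in [14, 10]. Al Taki and Lacave [1] proved a log-Lipschitz estimate up to the shore and obtained global classical solutions for $\omega_0\in C^1_c(\Omega)$.

For vanishing depth, these uniqueness and regularity theorems require the vorticity to vanish at the shore. A general smooth velocity field does not have this property.

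The known singularities come from swirl-free axisymmetric Euler flow in $\mathbb R^d$, which is (1) on a half-plane with $b=y^{d-2}$. Elgindi [7] proved blow-up for $C^{1,\gamma}$ velocities with small $\gamma$. The sharp range $\gamma<1/3$ in $\mathbb R^3$ was reached by Shkoller [18], Chen [4], Shao–Wei–Zhang–Zhang [17] and Bang–Cheskidov [2], and [17] covers $\gamma<1-2/d$ in every dimension $d\ge3$. All these data are non-smooth. Hou and Zhang [11] give numerical evidence of blow-up that includes vorticity not vanishing on the axis.

The constructions of Euler singularities from smooth data, such as [5, 8, 16], use swirl or non-axisymmetric flow and do not apply to (1).

**New result.** Call the lake *symmetric* if a reflection preserves $\Omega$ and $\varphi$.

**Theorem 1.** *There is an absolute constant $\alpha_0>0$ with the following property. For every symmetric lake with $0<\alpha\le\alpha_0$, there is $u_0\in C^\infty(\overline\Omega)$, with $\operatorname{div}(bu_0)=0$ and $u_0\cdot n=0$, whose smooth solution of (1) has a finite lifespan $T^*$. Moreover,*
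$$
\int_0^{T^*}\|\omega(t)\|_{L^\infty}\,dt=\infty,\qquad \sup_{t<T^*}\|u(t)\|_{C^{1/2}(\overline\Omega)}<\infty .
$$

An example is the unit disc with $b=(1-|x|^2)^\alpha$. Thus global regularity for smooth data fails in the class of lakes studied in [1, 3]. To my knowledge, this is the first singularity for (1) from smooth data.

The data are explicit, and multiplying them by a constant makes them arbitrarily small in any $C^k$. Non-zero vorticity on the shore is necessary: if $\alpha\le1$ and $\omega_0|_{\partial\Omega}=0$, then $\omega/b$ is bounded, and the solution is global by Proposition 2 below. The proof needs $\alpha$ small, and it does not cover the linear beach $\alpha=1$.

**Method.** Al Taki and Lacave use the fact that the degenerate velocity kernel obeys the usual Biot–Savart bounds up to the shore. This lets them compare an interior trajectory with a trajectory on the shore, and so keep the vorticity away from the shore.

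We take this comparison one order further, near a hyperbolic stagnation point of Kiselev–Šverák type [13]. It shows that the vorticity in a wide cone is determined by its values on the shore. Those values approximately follow a one-dimensional model of the kind proposed in [11].

We then attach to each shore particle an *age*, which is essentially the time integral of its vorticity. The shore is stretched exponentially in the age, in logarithmic coordinates. Consequently a sufficiently old particle always has an older neighbour, so the maximal age stays bounded while the solution is smooth. But ages grow at least linearly in time, which forces a singularity.

The use of a small exponent to make the hyperbolic strain dominant is inspired by [12, 7].

## 2. Preliminaries

### 2.1 Local theory

Given $\omega$, let $\psi$ be the finite-energy solution of $\operatorname{div}(b^{-1}\nabla\psi)=\omega$ with $\psi|_{\partial\Omega}=0$. Put $u=b^{-1}\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$. This field is tangent to the shore. We use three known estimates, with constants depending on the lake.

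* **(E1)** $\|u\|_{C^{1/2}}\lesssim\|\omega\|_{L^4}$ ([3, Theorem 2.3]; see also [1, §3.2]).
* **(E2)** $|u(X)-u(X')|\lesssim\|\omega\|_\infty|X-X'|\,(1+|\log|X-X'||)$ ([1, Theorem 2.1]).
* **(E3)** $\|u\|_{C^{k+1,1/2}}\lesssim_k\|\omega\|_{C^{k,1/2}}$ for $k\ge0$ ([9, Theorem 1], applied as in [1, §3.2]).

Only the case $k=0$ of (E3) needs to be quoted. In a conformal boundary chart, $\Theta=y^{-1-\alpha}\psi$ solves $y\Delta\Theta+(2+\alpha)\Theta_y=f$, where $f$ is a combination of $\omega$ and $u$ with smooth coefficients. The higher estimates follow by induction from difference quotients in $x$ and the identity
$$
\Theta_y(x,y)=\int_0^1z^{1+\alpha}(f-y\Theta_{xx})(x,zy)\,dz .
$$

**Proposition 2.** *Every $\omega_0\in C^\infty(\overline\Omega)$ generates a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\int_0^{T^*}\|\omega\|_\infty\,dt=\infty$.*

*Proof.* This is the standard argument for the Euler equations. By (E3), the iteration $\partial_t\omega_{n+1}+\operatorname{div}(u_n\omega_{n+1})=0$ is bounded in $C^{1,1/2}$ and contracts in $C^{1/2}$ for a short time. The contraction estimate also gives uniqueness. The usual transport and product estimates, together with (E3), give
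$$
\|\omega(t)\|_{C^{k,1/2}}\lesssim_k\|\omega_0\|_{C^{k,1/2}}+\int_0^t\|u\|_{C^1}\|\omega\|_{C^{k,1/2}}\,ds .
$$
Interpolation between (E2) and (E3) gives
$$
\|u\|_{C^1}\lesssim(1+\|\omega\|_\infty)\log(e+\|\omega\|_{C^{1/2}}).
$$
Gronwall's inequality yields persistence of smoothness and the continuation criterion. The pressure exists because $\Omega$ is simply connected. ∎

### 2.2 Flattening the shore

Write $X=(x,y)$, $\mathbb H=\{y>0\}$, $Q=\{x>0,\ y>0\}$ and $B_\rho=\{X\in\overline{\mathbb H}:|X|\le\rho\}$.

Choose a Riemann map $Z:\mathbb H\to\Omega$ that conjugates $x\mapsto-x$ to the symmetry of the lake. It is smooth up to the boundary. Put $J=|Z'|^2$ and $b\circ Z=\lambda y^\alpha$. The functions $J$ and $\lambda$ are smooth, positive and even in $x$. After dilating $\mathbb H$ and $\Omega$ and multiplying $b$ by a constant, we may assume that
$$
J(0)=\lambda(0)=1,\qquad \tfrac12\le J\lambda\le2\quad\text{on }B_1 .
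$$

Set $q=-\lambda^{-1}\,\omega\circ Z$, and write $\psi$ for $\psi\circ Z$. In the chart, particles move with velocity $U=(J\lambda)^{-1}y^{-\alpha}\nabla^\perp\psi$. The flow preserves the measure $J\lambda y^\alpha dX$, and
$$
q(X(t),t)=q_0(X(0))\Big(\frac{y(t)}{y(0)}\Big)^\alpha, \tag{2}
$$
$$
-\operatorname{div}(y^{-\alpha}\nabla\psi)=J\lambda^2q-y^{-\alpha}\nabla\psi\cdot\nabla\log\lambda . \tag{3}
$$

### 2.3 The data

Assume $\alpha\le1/100$ and put $\nu=\alpha/(1+\alpha)$. Fix a smooth even cutoff $\kappa$ that is nonincreasing on $[0,\infty)$, equals $1$ on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$. For small $L>0$, define
$$
g(x)=\frac{x}{(x^2+L^2)^{1/2+\nu/4}},\qquad q_0(x,y)=g(x)\kappa(x)\kappa(y),\qquad T=L^{\nu/4}.
$$
By uniqueness and (2), $q$ stays odd in $x$ and nonnegative on $Q$. We will show that $T^*\le T$ when $L$ is small.

**Constants.** The letters $c,C$ denote absolute positive constants, and $C_K$ may also depend on a parameter $K$. The letter $M$ denotes constants that may depend on the lake, on $\alpha$ and on the other parameters, but not on $L$. We choose $L$ last, so we may assume $MT\le\alpha$ for each of the finitely many such constants.

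Since $\omega/b$ is transported and $|g(x)|\le|x|^{-\nu/2}$,
$$
\int_\Omega|\omega|^4\le M\int_\Omega|\omega/b|^4\,b=M\int_\Omega|\omega_0|^4b^{-3}\le M .
$$
Hence (E1) gives
$$
\|\omega(t)\|_{L^4}+\|u(t)\|_{C^{1/2}}\le M\qquad(t<T^*). \tag{4}
$$

From now on, suppose for contradiction that $T^*>T$, and consider only $t\le T$. By (4), particles in $B_{10}$ move a distance at most $\alpha$. In particular, $q$ is supported in $B_1$.

## 3. The velocity near the origin

Weinstein's fundamental solution [19] of the operator $-y\Delta-(2+\alpha)\partial_y$ is
$$
E(X,X')=\frac1{2\pi}\int_0^\pi\frac{(y'\sin\vartheta)^{1+\alpha}}{D^{1+\alpha/2}}\,d\vartheta,\qquad D=|X-X'|^2+2yy'(1-\cos\vartheta).
$$
For bounded, compactly supported $f$, put $\Theta=\int E(\cdot,X')f(X')\,dX'$ and $\psi_f=y^{1+\alpha}\Theta$. Then $-\operatorname{div}(y^{-\alpha}\nabla\psi_f)=f$. By the maximum principle, $\psi_f$ is the only continuous solution that vanishes on $y=0$ and at infinity. Define
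$$
V[f]=y^{-\alpha}\nabla^\perp\psi_f=\big(-(1+\alpha)\Theta-y\Theta_y,\ y\Theta_x\big)=\int\mathcal B(\cdot,X')f(X')\,dX' .
$$

We need the kernel bounds used in [1, 3], uniformly in $\alpha$:
$$
|\nabla_X^j\mathcal B(X,X')|\le C|X-X'|^{-1-j},\qquad j=0,1,2. \tag{5}
$$
To verify them, scale to $|X-X'|=1$. The case $y'\le4$ is immediate because $D\ge1$. If $y'>4$, then
$$
D\asymp1+y^2\vartheta^2,\qquad |\nabla D|\le C(1+D/y),\qquad \nabla^2D=2\,\mathrm{Id}.
$$
Therefore $|E|\le C$ and, for $1\le j\le3$,
$$
|\nabla^jE|\le C\int_0^\pi D^{-1/2}(D^{-1}+y^{-1})\,d\vartheta\le C/y .
$$
This proves (5).

When $f$ is odd in $x$, we may instead integrate over $Q$ against
$$
\widetilde E(X,X')=E(X,(x',y'))-E(X,(-x',y')).
$$
This also defines $V[f]$ for bounded odd $f$ supported in a vertical strip. For such $f$, put
$$
S_f(\rho)=\int_{Q\setminus B_{4\rho}}kf,\qquad k(X)=\frac{(2+\alpha)I}{\pi}\,\frac{xy^{1+\alpha}}{|X|^{4+\alpha}},\qquad I=\int_0^\pi\sin^{1+\alpha}\vartheta\,d\vartheta .
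$$

With $Y=(\rho,0)$, we measure $f$ at scale $\rho$ by
$$
N_f(\rho)=\sup_{z\ge1}z^{-3/2}\Big(\frac1{(z\rho)^2}\int_{B_{z\rho}}|f|^4\Big)^{1/4}+|f(Y)|+\sup_{0<|X-Y|\le\rho/2}\frac{|f(X)-f(Y)|}{(|X-Y|/\rho)^{1/2}} .
$$
For a vector field $R$ that is differentiable at $Y$, put
$$
[R]_\rho=\frac{|R(Y)|}\rho+|\nabla R(Y)|+\sup_{X\in B_{2\rho}\setminus\{Y\}}\frac{|R(X)-R(Y)-\nabla R(Y)(X-Y)|}{\rho^{-1/2}|X-Y|^{3/2}} .
$$
In particular, $|R|\le C\rho[R]_\rho$ on $B_{2\rho}$. Let $H(X)=(-(1+\alpha)x,\,y)$.

The next lemma is a version of the key lemma of [13] that requires regularity only at one point of the shore.

**Lemma 3.** $[\,V[f]-S_f(\rho)H\,]_\rho\le CN_f(\rho)$.

*Proof.* Scale to $\rho=1$ and write $N=N_f(1)$.

For $|X|\le|X'|/2$, the kernel $\widetilde E$ is smooth in $X$, odd in $x$ and even in $y$. It is jointly homogeneous of degree $-1$, and its linear term is $xk(X')$. Hence
$$
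|\nabla_X^j(\widetilde E-xk(X'))|\le C|X'|^{-4}\qquad(j\le3,\ |X|\le2,\ |X'|\ge4).
$$
Summing over dyadic annuli, we see that the part of $f$ outside $B_4$ produces $S_f(1)H$ plus a field whose $C^2(B_2)$ norm is at most $CN$.

Let $\zeta$ be a radial cutoff that equals $1$ on $B_8$ and is supported in $B_9$. Set
$$
f_0=\frac1{2+\alpha}\operatorname{div}\big(y^{-\alpha}\nabla(\zeta y^{2+\alpha})\big).
$$
Then $f_0=1$ and $V[f_0]=(y,0)$ on $B_8$. It therefore remains to treat $f_1=f\mathbf 1_{B_4}-f(Y)f_0$.

We have $\|f_1\|_{L^4}\le CN$, and $|f_1(X')|\le N|X'-Y|^{1/2}$ for $|X'-Y|\le\frac12$. By (5), $|V[f_1]|\le CN$ on $B_2$. The matrix $\int\nabla_X\mathcal B(Y,X')f_1(X')\,dX'$ converges absolutely and has size at most $CN$.

Let $d=|X-Y|\le\frac18$. The Taylor remainder formed with this matrix is at most
$$
CNd^{1/2}\int_{|X'-Y|<2d}\frac{dX'}{|X-X'|}+CNd\int_{|X'-Y|<2d}\frac{dX'}{|X'-Y|^{3/2}}+Cd^2\int_{|X'-Y|\ge2d}\frac{|f_1|\,dX'}{|X'-Y|^3}.
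$$
Each term is at most $CNd^{3/2}$. For $d\ge\frac18$, the preceding bounds suffice. ∎

**Lemma 4.** *If $0<\rho\le2$ and $N_q(\rho)\le M\rho^{-1/2}$, then $[\,U-V[q]\,]_\rho\le M$.*

*Proof.* Apply (3) to $\zeta\psi$. On $B_8$ this gives
$$
\widetilde U:=y^{-\alpha}\nabla^\perp\psi=V[q]+V[e],\qquad e=(J\lambda^2-1)q+e_1 .
$$
Here $e_1$ is odd in $x$. It is a combination of $y^{-\alpha}\nabla\psi$ and $y^{-1-\alpha}\psi$ with smooth, compactly supported coefficients. Since
$$
y^{-1-\alpha}\psi(x,y)=\int_0^1z^\alpha(y^{-\alpha}\psi_y)(x,zy)\,dz,
$$
estimate (4) gives $\|e_1\|_{C^{1/2}}\le M$. By oddness, $|e_1|\le M|X|^{1/2}$.

Also $|J\lambda^2-1|\le M|X|$ on the support of $q$, and $\|q\|_{L^4}\le M$. It follows that $N_e(\rho)\le M\rho^{1/2}$ and $|S_e(\rho)|\le M$. By Lemma 3, $[V[e]]_\rho\le M$.

Hölder's inequality gives $|S_q(\rho)|\le M\rho^{-1/2}$, so $[\widetilde U]_\rho\le M\rho^{-1/2}$. Finally, $U-\widetilde U$ is $\widetilde U$ times a smooth function vanishing at the origin. Hence $[U-\widetilde U]_\rho\le M\rho[\widetilde U]_\rho\le M$. ∎

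**Lemma 5.** *Let $W\in C_c^\infty(\mathbb R)$ be odd, and regard it as a function on $\mathbb H$ independent of $y$. Then, for $x>0$,*
$$
x\partial_x\Big(\frac{V_1[W](x,0)}x\Big)=-c_\alpha\int_0^\infty\Gamma(z)\,\partial_z\Big(\frac{W(zx)}z\Big)dz,
$$
*where*
$$
c_\alpha=\frac{(1+\alpha)I}{2\pi}\in[\tfrac14,1],\qquad \Gamma(z)=\frac{1+z^2}2\log\Big|\frac{1+z}{1-z}\Big|-z .
$$
*The kernel $\Gamma$ is positive. It is $O(z^3)$ at $0$ and $O(1/z)$ at infinity, and $\Gamma(z)\ge1/z$ for $z>1$.*

*Proof.* On $y=0$, the integral of $\widetilde E$ in $y'$ is a Frullani integral. It gives
$$
V_1[W](x,0)=-c_\alpha\int_0^\infty W(x')\log\Big|\frac{x+x'}{x-x'}\Big|\,dx' .
$$
Insert $W(x')=-x'\int_{x'}^\infty(W(r)/r)'\,dr$ and use
$$
\int_0^rx'\log\Big|\frac{x+x'}{x-x'}\Big|\,dx'=\frac{r^2-x^2}2\log\Big|\frac{x+r}{x-r}\Big|+xr .
$$
Dividing by $x$ and differentiating gives the formula. The properties of $\Gamma$ follow from the power series of the logarithm in $z$ and in $1/z$. ∎

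## 4. Proof of Theorem 1

### Shore variables

Let $\chi(a,t)$ be the position of the shore particle that starts at $(a,0)$, and let $a(x,t)$ be the inverse function. By symmetry, $\chi(0,t)=0$. Define
$$
\mu=\frac{a\,\partial_a\chi}{\chi},\qquad w=g(a)\Big(\frac a\chi\Big)^\nu,\qquad W=\kappa(a)w,\qquad \tau(a,t)=\int_0^tw(a,s)\,ds .
$$
Thus $\mu$ is the stretching of the shore in the coordinate $\log x$, $W$ is our approximation to $q$, and $\tau$ is the age.

We regard these quantities as functions of the current position $x$, except in time integrals along a particle. They extend continuously to $x=0$, and $W$ extends to a smooth odd function supported in $|x|<1$. For $0<x\le2$ we have $w\le Cx^{-\nu}$.

On the shore, put
$$
v=U_1/x,\qquad h=\partial_yU_2,\qquad \sigma=x\partial_xv .
$$
Along shore particles, $\frac d{dt}\log\chi=v$ and $\frac d{dt}\log\mu=\sigma$. The function
$$
P(a)=\frac{ag'(a)}{g(a)}+\nu=\frac\nu2+\Big(1+\frac\nu2\Big)\frac{L^2}{a^2+L^2}
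$$
takes values in $[\nu/2,1+\nu]$, and direct differentiation gives
$$
x\partial_x\log w=\frac P\mu-\nu,\qquad a\partial_a\tau=\int_0^t(P-\nu\mu)\,w\,ds . \tag{6}
$$

### The bootstrap hypotheses

Set $c_1=1/3200$ and $A=2/c_1$, and let $0<\delta\le1/(40A)$. Let $r(\tau)$ equal $-\delta$ on $[0,A]$ and $c_1$ on $[2A,\infty)$, and be affine in between.

Assume that, on a time interval $[0,t_1]\subset[0,T]$ and for all $0<x\le2$,
$$
\tau\le\alpha^{-1/2}, \tag{H1}
$$
$$
\sigma\ge r(\tau)w-M_2, \tag{H2}
$$
$$
N_{q-W}(x)\le\varepsilon w(x)+M_1 . \tag{H3}
$$
We will improve all three inequalities. The absolute parameters are chosen in the order $\delta,\varepsilon,K,\alpha_0$, where $K\ge2$ is the aperture of a cone. Then, given $\alpha$ and the lake, we choose $M_1$, $M_2$ and $L$, in this order.

### Step 1. Consequences on the shore

Consider a shore particle with $x\le\frac32$ at time $t$. Integrating (H2) and using $M_2T\le\alpha$, we get
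$$
\log\frac{\mu(t)}{\mu(s)}\ge\int_{\tau(s)}^{\tau(t)}r(\tau')\,d\tau'-\alpha\qquad(s\le t).
$$
Since $\mu(0)=1$, it follows that
$$
\mu(s)\le2\mu(t),\qquad \log\mu\ge c_1(\tau-2A)_+-\delta\min(\tau,2A)-\alpha . \tag{7}
$$
By (6), for $t>0$,
$$
x\partial_x\log\frac\tau w=\nu\Big(1-\frac1\tau\int_0^t\frac{\mu(s)}{\mu(t)}\,w\,ds\Big).
$$
Therefore, on $(0,\frac32]$,
$$
-\nu\le x\partial_x\log w\le\tfrac98,\qquad |x\partial_x\log(\tau/w)|\le\nu . \tag{8}
$$

### Step 2. The hyperbolic strain dominates

From (7) and (8) we have $N_W\le Cw+C$. Hence (H3) gives $N_q\le Cw+M$. Write $S=S_q$ and $\bar w=w+M$. Lemmas 3 and 4 yield
$$
[\,U-S(\rho)H\,]_\rho\le C\bar w(\rho)\qquad(0<\rho\le2). \tag{9}
$$
In particular,
$$
v=-(1+\alpha)S+O(\bar w),\qquad h=S+O(\bar w). \tag{10}
$$

We claim that
$$
S(\rho)\ge c\alpha^{-1}w(\rho)-M . \tag{11}
$$
If $\rho\ge e^{-1/\nu}/100$, this holds because $S\ge0$ and $w\le M$.

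Otherwise, put $\rho_j=2^{j+2}\rho$ for $0\le j\le1/\nu$. By (8) and (H3), the region $Q\cap(B_{2\rho_j}\setminus B_{\rho_j})$ contributes at least
$$
cw(\rho_j)-C(\varepsilon w(\rho_j)+M_1)
$$
to $S(\rho)$. Also $w(\rho_j)\ge w(\rho)/4$, by (8). The rest of $Q$ contributes a nonnegative amount. For small $\varepsilon$, summing over $j$ proves (11).

### Step 3. Comparing interior and shore trajectories

Put $\eta=y/x$. For $X\in Q\cap B_{3/2}$ with $\eta\le2K$, we have
$$
\Big|\frac{U_1(X)}x-v(x)\Big|\le C_K\bar w(x)\,\eta,\qquad \Big|\frac{U_2(X)}y-h(x)\Big|\le C_K\bar w(x)\,\eta^{1/2}. \tag{12}
$$
For $\eta\le1$, this is (9) at scale $x$ together with $U_2(x,0)=0$. For $1\le\eta\le2K$, use (9) at scale $|X|$, together with (8), (10) and the bound $|S(|X|)-S(x)|\le C_KN_q(x)$.

We also have
$$
|h(x)-h(x')|\le C\bar w(x)\,|\log(x/x')|^{1/2}\qquad\big(x,x'\le\tfrac32,\ |\log(x/x')|\le2\big). \tag{13}
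$$
Indeed, if $d=|x-x'|\le x/4$, expand $U_2(x',d)$ about both $(x,0)$ and $(x',0)$ using (9), and subtract. The general case follows in a bounded number of such steps.

Now take a particle with $X(t)\in Q\cap B_{5/4}$ and $\eta(t)\le K$. If $\alpha$ is small in terms of $K$, then (10)–(12) give
$$
\frac d{ds}\log\eta\ge c\alpha^{-1}w(x(s),s)-M
$$
as long as $\eta\le2K$. Going backward in time, we conclude that $\eta(s)\le2\eta(t)$ for all $s\le t$. Multiplying the differential inequality by $\eta^\gamma$ and integrating gives
$$
\int_0^t\bar w(x(s),s)\,\eta(s)^\gamma\,ds\le C\alpha\,\eta(t)^\gamma,\qquad\gamma\in\{\tfrac12,1\}. \tag{14}
$$

Let $x^*(s)$ be the shore trajectory with $x^*(t)=x(t)$. For $s\le s'$, let $\Phi_{s',s}$ be the shore flow from time $s'$ back to time $s$, in the coordinate $\log x$. By (7), its derivative lies in $(0,2]$. Moreover,
$$
\frac d{ds'}\Phi_{s',s}(\log x(s'))=\Phi'_{s',s}\cdot\Big(\frac{U_1}x-v\Big).
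$$
Integrating over $[s,t]$ and using (12) and (14), we obtain
$$
\Big|\log\frac{x(s)}{x^*(s)}\Big|\le C_K\alpha\,\eta(t)\qquad(0\le s\le t). \tag{15}
$$

Next define
$$
F(X(t))=\alpha\log\frac{y(t)}{y(0)}=\alpha\int_0^t\frac{U_2}y\,ds .
$$
Its value on the shore is $F(x,0)=\alpha\int_0^th(x^*(s),s)\,ds$. By (H1), $\int_0^t\bar w(x^*(s),s)\,ds\le2\alpha^{-1/2}$. This gives three estimates.

* By (12)–(15), $\ |F(X)-F(x,0)|\le C_K\alpha^{1/2}\eta^{1/2}$.
* By (13) and (7), $\ |F(x,0)-F(x',0)|\le C\alpha^{1/2}|\log(x/x')|^{1/2}$ when $|\log(x/x')|\le1$.
* By (10), $\alpha h=-\nu v+O(\alpha\bar w)$. Hence $|F(x,0)-\nu\log(a/x)|\le C\alpha^{1/2}$, where $a=a(x,t)$.

Write $(x_0,y_0)$ for the initial position of the particle. By (2),
$$
q(X,t)=\kappa(x_0)\kappa(y_0)\,w(x)\,e^{G(X)},\qquad G=\log\frac{g(x_0)}{g(a)}+F-\nu\log\frac ax . \tag{16}
$$
We have $|ag'/g|\le1$ and $|x\partial_x\log(a/x)|=|\mu^{-1}-1|\le1$. Combining these facts with (15) and the three estimates above gives
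$$
|G|\le C_K\alpha^{1/2},\qquad |G(X)-G(Y)|\le C_K\alpha^{1/2}\Big(\frac{|X-Y|}\rho\Big)^{1/2}. \tag{17}
$$
Both bounds hold within $B_{5/4}$. The first holds for $\eta\le K$, and the second for $Y=(\rho,0)$ and $|X-Y|\le\rho/2$.

### Step 4. An integral bound that includes the outflow region

We show that
$$
\Big(\rho^{-2}\int_{B_\rho}|q|^8\Big)^{1/8}\le Cw(\rho)\qquad(0<\rho\le\tfrac18). \tag{18}
$$

Take a particle that lies in $Q\cap B_\rho$ at time $t$. Let $s$ be the last time in $[0,t]$ at which $\eta\le1$, with $s=0$ if there is none. On $(s,t)$ we have $y\ge x$, so (9) and (11) give $\dot y\ge-My$. Hence $x(s)\le2\rho$.

By (15), or trivially if $s=0$, we have $x_0\le2a(2\rho,s)$. By (10) and (11), $v\le M$, so $a(2\rho,s)\le a(4\rho,t)$. Therefore
$$
x_0\le a_*:=2a(4\rho,t).
$$

Introduce the rescaled labels
$$
\xi_1=x_0/a_*\le1,\qquad \xi_2=a_*y_0^{1+\alpha}\rho^{-2-\alpha}.
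$$
The function $g(x)x^{\nu/2}$ is increasing. Thus (2) and (8) give
$$
q\le g(a_*)\,\xi_1^{-\nu/2}\Big(\frac\rho{y_0}\Big)^\alpha=g(a_*)\Big(\frac{a_*}\rho\Big)^\nu(\xi_1^{1/2}\xi_2)^{-\nu}\le Cw(\rho)\,(\xi_1^{1/2}\xi_2)^{-\nu}.
$$

The set $\{0<\xi_1\le1,\ 0<\xi_1^{1/2}\xi_2<\ell\}$ has area $2\ell$, and $y_0^\alpha\,dx_0\,dy_0=(1+\alpha)^{-1}\rho^{2+\alpha}d\xi$. Since the flow preserves $J\lambda y^\alpha dX$, it follows that
$$
\int_{Q\cap B_\rho\cap\{q>Cw(\rho)\ell^{-\nu}\}}y^\alpha\,dX\le C\ell\rho^{2+\alpha}\qquad(\ell>0).
$$
Because $16\nu<\frac12$, this implies $\int_{B_\rho}|q|^{16}y^\alpha\le Cw(\rho)^{16}\rho^{2+\alpha}$. The Cauchy–Schwarz inequality and $\int_{B_\rho}y^{-\alpha}\le C\rho^{2-\alpha}$ now give (18).

### Step 5. Improving (H3)

In $B_{1/5}$ the cutoffs in (16) equal $1$ and $W=w$. There $q-W=w(e^G-1)$ on the cone $\eta\le K$.

The rest of $Q\cap B_\rho$ has area at most $C\rho^2/K$. On that set we use Hölder's inequality and (18), which also holds for $W$ by (8). For $\rho\le\frac18$, we obtain
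$$
\Big(\rho^{-2}\int_{B_\rho}|q-W|^4\Big)^{1/4}\le(CK^{-1/8}+C_K\alpha^{1/2})\,w(\rho).
$$
For radii larger than $\frac18$, this average is bounded by a constant, because of (4) and $|W|\le C|x|^{-\nu}$.

It remains to bound the two pointwise terms of $N_{q-W}(\rho)$. For $\rho\le\frac18$, they are at most $C_K\alpha^{1/2}w(\rho)$, by (8) and (17).

For $\frac18\le\rho\le2$, they are at most $C_K$. To see this, recall that $q$ vanishes outside $B_1$, and use (16) and (17) in $B_{5/4}$. The cutoffs cause no difficulty: (7) and (15) give $|x_0(X)-x_0(Y)|\le C_K|X-Y|$, and $\kappa(y_0)=1$ when $y\le\frac15$.

Using $w(z\rho)\le z^{9/8}w(\rho)$ in the supremum over $z$, we conclude that
$$
N_{q-W}(\rho)\le(CK^{-1/8}+C_K\alpha^{1/2})\,w(\rho)+M_0 .
$$
The constant $M_0$ does not depend on $M_1$ or $M_2$, which entered only through conditions of the form $MT\le\alpha$. Choose $K$ large, then $\alpha_0$ small, and take $M_1\ge2M_0$. Then (H3) holds with its right side halved.

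### Step 6. Improving (H2)

For $\frac18\le x\le2$, we have $w\le C$, and (9) gives $|\sigma|\le M$. So let $x\le\frac18$, where $W=w$. Put
$$
j(z)=\frac{W(zx)}{z\,w(x)},\qquad\theta=\min(1,\tau(x)/A).
$$
The linear field $H$ contributes nothing to $\sigma$. Hence Lemmas 3–5 and (H3) give
$$
\sigma(x)\ge w(x)\Big(c_\alpha\int_0^\infty\Gamma(z)(-j'(z))\,dz-C\varepsilon\Big)-M . \tag{19}
$$

*The negative part of the integral.* The cutoff $\kappa$ is nonincreasing and $P\le1+\nu$. Therefore (6) and (7) give, at every point of the positive shore where $W>0$,
$$
xW'-W\le(1+\nu)(\mu^{-1}-1)W\le C\big(\delta\min(\tau,2A)+\alpha\big)W .
$$
Wherever $W(zx)>0$, (8) gives
$$
\frac{W(zx)}{w(x)}\le\max(z^{9/8},z^{-1/8}),\qquad \min(\tau(zx),2A)\le2A\,\theta^{1/2}\max(z^{5/8},z^{-1/8}).
$$
Since $A$ is an absolute constant,
$$
\int_0^\infty\Gamma\,(j')_+\,dz\le C(\delta\theta^{1/2}+\alpha)\int_0^\infty\frac{\Gamma(z)}{z^2}\max(z^{7/4},z^{-1/4})\,dz\le C(\delta\theta^{1/2}+\alpha).
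$$

*The positive part.* Suppose $\theta>0$ and put $z_0=36/\theta^2$. We claim that
$$
\int_1^{ez_0}(-j')_+\,dz\ge\tfrac14 . \tag{20}
$$
Since $j(1)=1$, this is clear unless $j\ge\frac12$ on all of $[1,ez_0]$.

In that case $zx<1$ and $w(zx)\ge zw(x)/2$ on this interval. For $z\in[z_0,ez_0]$, (8) then gives
$$
\tau(zx)\ge\tfrac12z^{1-\nu}\tau(x)\ge3A .
$$
By (7), $\mu(zx)\ge e$. By (6), the logarithmic derivative $xW'/W$ at the point $zx$ is then at most $\frac12$. Thus $-zj'\ge j/2\ge\frac14$ on $[z_0,ez_0]$, which proves (20).

On $(1,ez_0]$ we have $\Gamma\ge\theta^2/100$. Hence
$$
c_\alpha\int_0^\infty\Gamma\,(-j')_+\,dz\ge\frac{\theta^2}{1600}=2c_1\theta^2 .
$$
This inequality is trivially true when $\theta=0$.

Insert both bounds in (19), and use $C\delta\theta^{1/2}\le\frac12c_1\theta^2+C\delta^{4/3}$. This gives
$$
\sigma\ge\big(\tfrac32c_1\theta^2-C\delta^{4/3}-C\varepsilon-C\alpha\big)w-M .
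$$
The constants $C$ here do not depend on $\delta$, $\varepsilon$ or $K$. Fix $\delta$ so that $C\delta^{4/3}\le\delta/2$, and require $C\varepsilon+C\alpha_0\le\delta/2$. Since $\delta\le c_1/2$, we obtain
$$
\sigma\ge(\tfrac32c_1\theta^2-\delta)w-M\ge r(\tau)w-M .
$$
This $M$ depends on $M_1$ but not on $M_2$. Taking $M_2=2M$ improves (H2).

### Step 7. Improving (H1): the maximum principle

Suppose that the maximum of $\tau$ over $0\le x\le2$ equals $\alpha^{-1/2}$ at some time $t\le t_1$. We have $\tau=0$ at $x=0$ and $\tau\le CT$ for $x\ge1$. The maximum is therefore attained at a point of $(0,1)$, where $\partial_a\tau=0$. By (6), along that particle,
$$
\nu\int_0^t\mu w\,ds=P\tau\le2\alpha^{-1/2}.
$$
On the other hand, (7) gives $\mu(s)\ge e^{c_1\tau(s)-5}$, and $w\,ds=d\tau$. Hence
$$
\frac{\nu}{e^5c_1}\Big(e^{c_1\alpha^{-1/2}}-1\Big)\le2\alpha^{-1/2}.
$$
This is false for $0<\alpha\le\alpha_0$ if $\alpha_0$ is small. So (H1) holds strictly.

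### Conclusion

The three quantities
$$
\sup_x\tau,\qquad \sup_x\big(r(\tau)w-\sigma\big),\qquad \sup_x\frac{N_{q-W}(x)}{\varepsilon w(x)+M_1}
$$
are continuous on $[0,T]$. Indeed, the solution is smooth, so $\tau$, $w$ and $\sigma$ are continuous up to $x=0$, and $q-W$ is continuous in time with values in $C^1$. Also $f\mapsto N_f(x)$ is a seminorm bounded by $C\|f\|_{C^1}$ for $x\le2$.

At $t=0$ we have $\tau=0$, $\mu=1$ and $q-W=W(x)(\kappa(y)-1)$. Thus (H1) and (H3) hold strictly when $M_1$ is large. The argument of Step 6 at $t=0$ uses only these facts, so (H2) also holds strictly.

By Steps 5–7 and continuity, (H1)–(H3) hold on all of $[0,T]$.

Now consider the shore particle with label $a=L$. Since $v\le M$, it satisfies $\chi(L,t)\le2L$. Along this particle $w\ge g(L)/2\ge L^{-\nu/2}/4$, so its age at time $T$ is at least
$$
\tfrac14L^{-\nu/2}\,T=\tfrac14L^{-\nu/4}.
$$
For small $L$ this exceeds $\alpha^{-1/2}$, which contradicts (H1).

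Therefore $T^*\le L^{\nu/4}$. Proposition 2 gives $\int_0^{T^*}\|\omega\|_\infty\,dt=\infty$, and (4) gives the uniform $C^{1/2}$ bound. ∎
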